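\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathrm d}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{From Ginzburg--Landau to modified KPZ}
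\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider one-dimensional asymmetric Ginzburg--Landau models with $n\ge2$ conserved quantities, one of which is not driven. The interaction is nearest-neighbour, the potential is a generic uniformly convex function, and no parameter is scaled. We prove that, in equilibrium and on the time scale $N^{3/2}$, the $n-1$ moving normal modes converge to independent solutions of a scale-invariant stochastic Burgers equation whose linear part generates a totally skewed $3/2$-stable process. All coefficients are explicit. This identifies the \emph{modified KPZ} class of nonlinear fluctuating hydrodynamics: it is a one-parameter family of non-Gaussian fixed points, none of which is the KPZ fixed point. The main tool is a second order Boltzmann--Gibbs principle which is valid on the KPZ time scale.
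\end{abstract}

\section{Introduction}

A central aim of non-equilibrium statistical mechanics is to list the laws that can govern the large-scale fluctuations of conserved quantities, and to derive them from local dynamics. In one dimension, nonlinear fluctuating hydrodynamics (NLFH) proposes such a list. Its predictions concern systems whose asymmetry is of order one, observed on superdiffusive time scales. Most derivations of non-linear limits for several conservation laws concern instead a vanishing asymmetry and the diffusive time scale. In this article we work in the regime of the predictions, and we treat the entry of the list for which the theory does not provide the limit.

\subsection{Nonlinear fluctuating hydrodynamics and the modified KPZ class}

In NLFH \cite{Sp,SS,PSSS} one diagonalises the linearised Euler equations, which gives normal modes $\phi_\alpha$ with distinct velocities $v_\alpha$, and expands the current of $\phi_\alpha$ as
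\[
v_\alpha\phi_\alpha+\sum_{\beta,\gamma}G^\alpha_{\beta\gamma}\phi_\beta\phi_\gamma+\cdots .
\]
The large-scale behaviour is read off from the diagonal entries $G^\alpha_{\beta\beta}$. If they all vanish, the mode is diffusive. The self-coupling $G^\alpha_{\alpha\alpha}$ produces the dynamical exponent $3/2$ and the KPZ fixed point \cite{PS,MQR}. A coupling to another mode with exponent $z$ produces the exponent $1+1/z$ and a L\'evy scaling function. The smallest exponent prevails.

There is one tie. If a mode is coupled both to itself and to a diffusive mode, the two mechanisms give the same exponent $3/2$. This case is called \emph{modified KPZ} \cite{SS,PSSS}. Every other class comes with a conjectured scaling function in closed form. For this one only an approximate mode coupling equation is available, and the scaling function is listed as unknown in \cite{PSSS2}; see also \cite{Sch}.

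\subsection{Earlier results}

Cannizzaro, Gon\c calves, Misturini and Occelli \cite{CGMO} proved that the two normal modes of the ABC model with asymmetry $N^{-1/2}$ converge, in diffusive time, to stochastic Burgers or Ornstein--Uhlenbeck equations, and that the crossed terms produce no further non-linearity. They ask to go beyond the diffusive time scale, and they suggest that models with larger single-site spaces may show other universal behaviours. Results of the same weakly non-linear type have since been obtained for anharmonic chains \cite{HO} and for an exclusion process with mass and energy \cite{DS}. The ABC model with long jumps is studied in \cite{CCGO}.

Without scaling the parameters, the $3/2$-L\'evy class was derived for harmonic chains with noise \cite{BGJ,JKO}, where the correlation functions satisfy closed equations. Fractional Burgers equations arise from one-component systems with long jumps \cite{GJ18,Se}; there the fractional operator is already present in the microscopic dynamics. In dimension two, superdiffusive limits at fixed coupling are known and are Gaussian \cite{CKM,Mo}. We know of no derivation of the modified KPZ class.

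\subsection{Our contribution}

We take an asymmetric Ginzburg--Landau model with $n$ conserved quantities and assume that one of them, mode $0$, carries no Euler current. This mode is diffusive, with some diffusion coefficient $D$. We prove that the other modes converge to independent stationary solutions of
\begin{equation}\label{eq:intro}
\partial_tU=-\sigma_\alpha(-i\partial_y)U-G^\alpha_{\alpha\alpha}\,\partial_y(U^2)+\text{noise},\qquad
\sigma_\alpha(\ell)=\frac{(G^\alpha_{00})^2}{2\sqrt{D|v_\alpha|}}\,|\ell|^{3/2}\bigl(1+i\sgn(v_\alpha\ell)\bigr).
\end{equation}
The model is not assumed to be integrable, attractive or weakly asymmetric. Equation \eqref{eq:intro} is invariant under the $1:2:3$ scaling and contains one dimensionless parameter, which is a continuous function of the microscopic data. Modified KPZ is therefore a line of fixed points. In particular, self-coupling alone does not imply convergence to the KPZ fixed point. The theorem also proves the decoupling hypothesis for these models and, when $G^\alpha_{\alpha\alpha}=0$, the $3/2$-L\'evy prediction with its exact constant.

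Let us explain the main idea. The symmetric part of the generator relaxes a wave of wave number $q$ at rate $q^2$. The usual second order Boltzmann--Gibbs principle \cite{GJ14} relies on this rate and is too weak on the time scale $N^{3/2}$. However, when $G^\alpha_{00}\ne0$ the local value of mode $\alpha$ can be read from the local \emph{variance} of mode $0$. We replace one factor of the non-linearity by this variance, measured at wave numbers of order $\sqrt{|q|}$. It is at rest, while the other factor moves, so the product oscillates. This improves the rate $q^2$ to $|q|^{3/2}$, by means of one explicit cubic test function.

Several ingredients are borrowed. They are the Kipnis--Varadhan inequality \cite{KLO}, correctors in the style of \cite{LY}, the comparison with free particles of \cite{LQSY}, integration by parts in replacement lemmas \cite{JM}, and the quadratic corrector of the harmonic chain \cite{BGJ}. Energy solutions come from \cite{GJ14,GuJ}. For their uniqueness we use the chaos expansion of \cite{GP} and a summability argument of the kind found in \cite{HTV}. Critical equations of this type are also within the scope of \cite{GPP}, and we do not claim the uniqueness method as new.

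The result has three limitations. We work in equilibrium. We assume that the whole Euler current of mode $0$ vanishes, which is more than $G^0_{\beta\beta}=0$. Finally, the argument needs $G^\alpha_{00}\ne0$. It therefore does not treat the pure KPZ class, and in particular not the ABC model at fixed asymmetry, where the entries $G^\alpha_{\beta\beta}$ with $\beta\neq\alpha$ vanish.

\subsection{Outline}

Section \ref{sec:results} contains the model and the results. In Section \ref{sec:mart} we decompose the fields and find the martingales that drive the limit. The main theorem is proved in Section \ref{sec:proof}. It rests on replacement estimates, which are proved in Section \ref{sec:cross}, and on the Boltzmann--Gibbs principle, which is proved in Section \ref{sec:BG}. Appendix \ref{app:mct} makes the link with mode coupling theory and Appendix \ref{app:uniq} deals with the limit equation.

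\section{Statement of results}\label{sec:results}

\subsection{The model}

Fix $n\ge2$ and label the coordinates of $\R^n$ by $0,\dots,n-1$. Let $V\colon\R^n\to\R$ be smooth with $cI\le\nabla^2V\le CI$ for some $c,C>0$. Let $M$ and $B$ be symmetric $n\times n$ matrices, with $M$ positive definite. A configuration is $\eta=(\eta_x)_{x\in\T_\Lambda}$, where $\eta_x\in\R^n$ and $\T_\Lambda=\Z/\Lambda\Z$. With $\xi_x=\nabla V(\eta_x)$, the dynamics is
\begin{equation}\label{eq:sde}
\dd\eta_x=\Bigl[M(\xi_{x+1}-2\xi_x+\xi_{x-1})-\tfrac12B(\xi_{x+1}-\xi_{x-1})\Bigr]\dd s+\sqrt{2M}\,(\dd W_x-\dd W_{x-1}),
\end{equation}
where the $W_x$ are independent standard Brownian motions in $\R^n$. Put $\partial_x=\nabla_{\eta_x}$ and $D_x=\partial_{x+1}-\partial_x$. The generator is $L=S+A$, with
\[
S=\sum_x\bigl(D_x-\xi_{x+1}+\xi_x\bigr)\cdot MD_x,\qquad A=-\frac12\sum_xB(\xi_{x+1}-\xi_{x-1})\cdot\partial_x .
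\]
Let $\nu$ be the product probability measure with marginal proportional to $e^{-V}$. In $L^2(\nu)$, $S$ is symmetric and $A$ is antisymmetric. We always start the process from $\nu$. Its time reversal is then the same model with $-B$ in place of $B$. Adding a linear function to $V$ changes the densities but not the dynamics, so all equilibria are covered.

An affine change of variables with linear part $P$ replaces $M,B$ by $PMP^{\mathsf T},PBP^{\mathsf T}$. We may thus assume that, at a single site,
\[
\E[\eta^\alpha]=0,\qquad \E[\eta^\alpha\eta^\beta]=\delta_{\alpha\beta},\qquad B=\operatorname{diag}(v_0,\dots,v_{n-1}).
\]
The coordinates $\eta^\alpha$ are then the normal modes, and the coupling matrices are (see Appendix \ref{app:mct})
\begin{equation}\label{eq:G}
G^\alpha_{\beta\gamma}=-\tfrac12v_\alpha\,\kappa_{\alpha\beta\gamma},\qquad\kappa_{\alpha\beta\gamma}=\E[\eta^\alpha\eta^\beta\eta^\gamma].
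\end{equation}
We make two assumptions.
\begin{itemize}
\item[\textbf{(H1)}] The velocities $v_\alpha$ are distinct, and $v_0=0$.
\item[\textbf{(H2)}] $G^\alpha_{00}\ne0$ for all $\alpha\ge1$.
\end{itemize}
Assumption (H1) is strict hyperbolicity together with $\det B=0$. Assumption (H2) only asks that some third moments do not vanish. We write $w=\eta^0$ and $D=M_{00}$.

For $n=2$ this is a driven field coupled through $V$ to an undriven one. An example with $n=3$ is a viscous isothermal chain with stretch $r$, momentum $p$ and a diffusing concentration $c$. There $V=p^2/2+V_1(r,c)$, the only non-zero entries of $B$ are $B_{rp}=B_{pr}=-1$, and the moving modes are the two sound modes.

\subsection{Fluctuation fields}

Let $N\to\infty$ be the scaling parameter, and let $\Lambda=\Lambda_N$ be any sequence with $\Lambda/N\to\infty$. Write $\tilde f(\ell)=\int f(y)e^{-i\ell y}\dd y$. Our test functions form the space $\cS_0$ of real functions with $\tilde f\in C_c^\infty(\R\setminus\{0\})$, which is dense in $L^2(\R)$. With $f^N(x)=\sum_{l\in\Z}f((x+l\Lambda)/N)$, define
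\begin{align*}
U^{N,\alpha}_t(f)&=N^{-1/2}\sum_{x\in\T_\Lambda}f^N(x-v_\alpha tN^{3/2})\,\eta^\alpha_x(tN^{3/2}),\qquad\alpha\ge1,\\
U^{N,0}_t(f)&=N^{-1/2}\sum_{x\in\T_\Lambda}f^N(x)\,w_x(tN^2).
\end{align*}

\subsection{Energy solutions to the critical Burgers equation}

Given $\fd>0$, $\epsilon=\pm1$ and $\lambda\in\R$, let $\sigma(\ell)=\fd|\ell|^{3/2}(1+i\epsilon\sgn\ell)$ and consider, on $\R$,
\begin{equation}\label{eq:cbe}
\partial_tU=-\sigma(-i\partial_y)U-\lambda\,\partial_y(U^2)+\sqrt{2\fd}\,(-\Delta)^{3/8}\dot W,
\end{equation}
where $\dot W$ is a space-time white noise. For $f,g\in\cS_0$ let $\Sigma f\in\cS_0$ have Fourier transform $\bar\sigma\tilde f$, and put $\cE(f,g)=\frac{\fd}{2\pi}\int|\ell|^{3/2}\tilde f\,\overline{\tilde g}\,\dd\ell$.

Fix a function $\iota$ such that $\tilde\iota$ is smooth and even, takes values in $[0,1]$, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For a white noise $U$, let $\mathcal Q^K(U;f)$ be the double Wiener integral of $f(y)K\iota(K(y-y'))$. This is a regularisation of $\int U^2f$, and its variance is $O(K)$.

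\begin{defin}\label{def:energy}
Let parameters $(\fd_\alpha,\epsilon_\alpha,\lambda_\alpha)$ be given for finitely many indices $\alpha$. A family of continuous processes $(U^\alpha_t(f))_{t\in[0,T]}$, linear in $f\in\cS_0$, is a \emph{stationary energy solution} of the corresponding system of equations \eqref{eq:cbe} if:
\begin{itemize}
\item[(i)] for each $t$, the $U_t^\alpha$ are independent standard white noises;
\item[(ii)] for each $f$ there are continuous processes $\cB^\alpha(f)$, starting from $0$, and constants $C,K_0$ such that, for $s<t$ and $K\ge K_0$,
\[
\E\Bigl|\cB^\alpha_t(f)-\cB^\alpha_s(f)-\int_s^t\mathcal Q^K(U^\alpha_r;f)\,\dd r\Bigr|^2\le C(t-s)K^{-1/2};
\]
\item[(iii)] the processes
\[
\cM^\alpha_t(f)=U^\alpha_t(f)-U^\alpha_0(f)+\int_0^tU^\alpha_r(\Sigma_\alpha f)\,\dd r-\lambda_\alpha\cB^\alpha_t(f')
\]
are martingales in the filtration of the whole family, and $\langle\cM^\alpha(f),\cM^\beta(g)\rangle_t=2t\,\delta_{\alpha\beta}\,\cE_\alpha(f,g)$;
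\item[(iv)] the reversed processes $(U^\alpha_{T-t},\cB^\alpha_T-\cB^\alpha_{T-t})$ satisfy (iii) with parameters $(\fd_\alpha,-\epsilon_\alpha,-\lambda_\alpha)$.
\end{itemize}
\end{defin}

\begin{thm}\label{thm:uniq}
Stationary energy solutions are unique in law, and their components are independent.
\end{thm}

\subsection{Main result}

\begin{thm}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}, and fix $T>0$. The fields $(U^{N,\alpha})_{\alpha\ge1}$ converge in law to independent stationary energy solutions $(U^\alpha)_{\alpha\geq1}$ of \eqref{eq:cbe}, with
\begin{equation}\label{eq:const}
\fd_\alpha=\frac{(G^\alpha_{00})^2}{2\sqrt{D|v_\alpha|}},\qquad\epsilon_\alpha=\sgn v_\alpha,\qquad\lambda_\alpha=G^\alpha_{\alpha\alpha}.
\end{equation}
The field $U^{N,0}$ converges to the stationary solution of $\partial_tU=D\Delta U+\sqrt{2D}\,\partial_y\dot W$. In both cases the convergence holds in the uniform topology on $[0,T]$, jointly for any finite set of test functions in $\cS_0$.
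\end{thm}

The next statement describes the limit.

\begin{prop}\label{prop:new}
Let $U$ be a stationary energy solution of \eqref{eq:cbe}. For $r>0$, the process $r^{-1/2}U_{r^{3/2}t}(f(\cdot/r))$ has the same law as $U_t(f)$. Moreover, for $f,g\in\cS_0$, as $t\downarrow0$,
\begin{align}
\E[U_t(f)U_0(g)]&=\int fg-t\int(\Sigma f)g+o(t),\label{eq:two}\\
\E[U_t(f)U_0(g)^2]&=2\lambda t\int f'g^2+o(t).\label{eq:three}
\end{align}
\end{prop}

\begin{rem}
By \eqref{eq:three}, $U$ is not Gaussian if $\lambda\ne0$. By \eqref{eq:two}, $\|f\|_{L^2}^2-\E[U_t(f)U_0(f)]$ is of order $t$. For a two-point function $t^{-2/3}\Phi(t^{-2/3}y)$ in which $\Phi$ is a probability density with finite variance, such as that of the stationary KPZ fixed point \cite{PS}, this quantity is $O(t^{4/3})$. So $U$ is never the KPZ fixed point. The two expansions also show that the law of $U$ determines $\lambda/\fd$, which is unchanged by rescaling. If $G^\alpha_{\alpha\alpha}\ne0$, varying $M$ alone produces a continuum of different limits.
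\end{rem}

\begin{rem}
If $G^\alpha_{\alpha\alpha}=0$, the limit is Gaussian and its two-point function has Fourier transform $e^{-t\sigma_\alpha(\ell)}$. This is the maximally skewed $3/2$-L\'evy peak of mode coupling theory. Note also that $\Lambda_N$ may grow arbitrarily fast, so the ring only serves as a substitute for $\Z$.
\end{rem}

\section{Associated martingales}\label{sec:mart}

\subsection{Notation}

Wave numbers belong to $(2\pi/\Lambda)\Z\cap(-\pi,\pi]$, and $\Av m=\Av_qm(q)=\Lambda^{-1}\sum_qm(q)$. For a function $F$ of one site, let $\hat F(p)=\Lambda^{-1/2}\sum_xe^{-ipx}F(\eta_x)$. With $\omega(p)=4\sin^2(p/2)$,
\begin{equation}\label{eq:gen}
S\hat\eta(p)=-\omega(p)M\hat\xi(p),\qquad A\hat\eta^\beta(p)=-iv_\beta\sin(p)\,\hat\xi^\beta(p).
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(\nu)$, $\|g\|_1^2=\sum_x\|M^{1/2}D_xg\|^2$, and $\|\cdot\|_{-1}$ for the dual norm.

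The fields can be written as
\[
U^{N,\alpha}_t(f)=\sum_ka_f(k)e^{iv_\alpha ks}\hat\eta^\alpha(k)\Big|_{s=tN^{3/2}},\qquad a_f(k)=(N/\Lambda)^{1/2}\tilde f(-Nk).
\]
Here $\sum_k|a_f(k)|^2\to\|f\|_{L^2}^2$, and $a_f$ is supported on $R^{-1}\le N|k|\le R$ for some $R$. From now on $k$ always lies in this range. All bounds are uniform in $k$ and $\Lambda$, and implicit constants may depend on $f$ and on the model.

For a multiplier $m$, with $\check m(r)=\Av_qm(q)e^{iqr}$, define
\[
Q_m[F,G](k)=\Lambda^{-1/2}\sum_qm(q)\hat F(q)\hat G(k-q)=\Lambda^{-1/2}\sum_{x,y}e^{-iky}\check m(y-x)F(\eta_x)G(\eta_y).
\]
Let $Q^\circ_m[F,G]$ be the last sum restricted to $x\ne y$, and let $Q_m^\circ[\beta,\gamma]=Q_m^\circ[\eta^\beta,\eta^\gamma]$. For centred $F,G$,
\begin{equation}\label{eq:diag}
Q_m[F,G]=Q_m^\circ[F,G]+(\Av m)\,\widehat{FG}(k),\qquad\|Q^\circ_m[F,G]\|^2\lesssim\Av|m|^2 .
\end{equation}
Put $q_0=N^{-1/3}$ and $\fm(q)=\mathbf 1_{|q|\le q_0}$. A multiplier is \emph{admissible} if it is bounded uniformly in $N$ and vanishes for $|q|>q_0$.

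For a polynomial $\chi$, let $\nabla_p\chi$ be its gradient in the variable $\hat\eta(p)$. The Poincar\'e inequality for $\nu$ and Parseval's identity give
\begin{equation}\label{eq:poly}
\Var\chi\lesssim\sum_p\|\nabla_p\chi\|^2,\qquad\|\chi\|_1^2\lesssim\sum_pp^2\|\nabla_p\chi\|^2 .
\end{equation}
In particular $\Var Q_\theta[\eta^\beta,\eta^\gamma](l)\lesssim\Av|\theta|^2$ for every wave number $l$. The mean of this form is zero unless $l=0$ and $\beta=\gamma$.

\subsection{Negligible terms}

Fix $\alpha\ge1$. Consider observables $Y=Y(k)$ which are multiplied by $e^{ik}$ when the configuration is shifted by one site. Different values of $k$ are then orthogonal for each of our three norms. Set
\[
\cI_t[Y](f)=\frac1N\int_0^{tN^{3/2}}\sum_ka_f(k)e^{iv_\alpha ks}Y(k)(\eta(s))\,\dd s,\qquad
\sn{Y}^2=\limsup_{N\to\infty}\E\sup_{t\le T}|\cI_t[Y](f)|^2 .
\]
We write $Y\approx Y'$ if $\sn{Y-Y'}=0$. A \emph{corrector} is a polynomial $\chi(k)$ of degree at most three with $\|\chi\|^2\lesssim N^{3/2}$, such that $\|\chi\|_1$ and $\|A\chi\|$ are bounded by a power of $N$. The last condition will be clear in every case below.

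\begin{lem}\label{lem:KV}
If $Y=Y_1+Y_2+(iv_\alpha k+A)\chi$ and $\chi$ is a corrector, then
\[
\sn Y^2\lesssim\limsup_N\,\sup_k\Bigl\{TN^{-1/2}\bigl(\|Y_1\|_{-1}^2+\|\chi\|_1^2\bigr)+T^2N\|Y_2\|^2\Bigr\}.
\]
Moreover, $N^{-1}\chi_s$ tends to $0$ in $L^2$, uniformly on $[0,TN^{3/2}]$, where $\chi_s=\sum_ka_f(k)e^{iv_\alpha ks}\chi(k)(\eta(s))$.
\end{lem}

\begin{proof}
For $Y_2$ use Cauchy--Schwarz. For $Y_1$ use the Kipnis--Varadhan inequality
\[
\E\sup_{t\le\tau}\Bigl|\int_0^tF_s(\eta(s))\,\dd s\Bigr|^2\lesssim\int_0^\tau\|F_s\|_{-1}^2\,\dd s ;
\]
the proof of \cite[Lemma 2.4]{KLO} applies to time-dependent $F$. For the last term, subtract It\^o's formulas for the process and for its reversal:
\begin{equation}\label{eq:LZ}
\chi_t-\chi_s=\int_s^t(\partial_r+A)\chi_r\,\dd r+\tfrac12(\text{forward martingale}-\text{backward martingale}).
\end{equation}
Both martingales have variance $O((t-s)\sup_k\|\chi(k)\|_1^2)$. By Doob's inequality, it remains to prove the last assertion.

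Under a log-concave measure, the $L^p$ norms of a polynomial of bounded degree are all equivalent, with constants that do not depend on the dimension \cite{CW}. Hence the maximum of $|\chi_s|$ over a time grid of mesh $N^{-C}$ is $O(N^{3/4+\varepsilon})$ in $L^2$, for any $C,\varepsilon>0$. Between grid points use \eqref{eq:LZ}. Bound the integral by Cauchy--Schwarz, and the martingales by Burkholder's inequality in $L^4$; their brackets are time integrals of polynomials. For large $C$, the largest of these oscillations is $O(1)$ in $L^2$.
\end{proof}

Thus $Y\approx0$ if $\|Y\|^2_{-1}=o(N^{1/2})$ or $\|Y\|^2=o(N^{-1})$. For a centred $F$ put $F_\beta=\E[F\eta^\beta]$. We call $F$ \emph{fast} if it is centred and all the $F_\beta$ vanish. By the integration by parts formula $\E[\xi^\gamma F]=\E[\partial F/\partial\eta^\gamma]$, the following functions are fast:
\begin{equation}\label{eq:fast}
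\xi^\gamma-\eta^\gamma,\qquad\eta^\beta\xi^\gamma-\delta_{\beta\gamma},\qquad(w^2-1)\xi^\gamma\quad(\text{the last one for }\gamma\ge1).
\end{equation}

We now state the estimates that will be proved in Sections \ref{sec:cross} and \ref{sec:BG}.

\begin{lem}[Replacements]\label{lem:repl}
Let $F,G$ be centred and square integrable.
\begin{itemize}
\item[(a)] If $F$ is fast, then $\|\hat F(k)\|_{-1}^2\lesssim N$.
\item[(b)] If $m$ is bounded, then $Q^\circ_m[F,G]\approx\sum_{\beta,\gamma}F_\beta G_\gamma Q^\circ_m[\beta,\gamma]$.
\item[(c)] If $m$ is admissible, then $Q_m[\eta^\beta,\xi^\gamma]\approx Q_m^\circ[\beta,\gamma]\approx Q_m[\xi^\beta,\eta^\gamma]$.
\item[(d)] If $b(k)=O(N^{-1/2})$, then $b\,\hat F(k)\approx b\,F_\alpha\hat\eta^\alpha(k)$.
\item[(e)] $v_\alpha(\hat\xi^\alpha-\hat\eta^\alpha)(k)\approx\sum_{\beta,\gamma}G^\alpha_{\beta\gamma}Q^\circ_\fm[\beta,\gamma]$.
\end{itemize}
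\end{lem}

\begin{thm}[Crossed fields]\label{thm:cross}
Let $m$ be admissible. Then $Q^\circ_m[\beta,\gamma]\approx0$ if $\beta\ne\gamma$. The same holds if $\beta=\gamma\ne\alpha$ and $m$ is supported on $|q|\le C/N$ for a fixed $C$.
\end{thm}

\begin{thm}[Second order Boltzmann--Gibbs principle]\label{thm:BG}
There is $K_0=K_0(R)$ such that, if $\beta\ge1$, $K\ge K_0$, and $m$ is admissible with $|m|\le1$ and $m(q)=0$ for $|q|<K/N$, then
\[
\sn{Q^\circ_m[\beta,\beta]}^2\lesssim TK^{-1/2}.
\]
\end{thm}

\subsection{The contribution of the static mode}

The Brownian motions in \eqref{eq:sde} have no direct effect on $U^{N,\alpha}$ in the limit. The noise and the linear part of \eqref{eq:cbe} are both created by the term $w^2$ in the current. Below, $o(1)$ is a process whose supremum on $[0,T]$ tends to $0$ in $L^2$.

\begin{prop}\label{prop:static}
With the parameters \eqref{eq:const},
\[
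G^\alpha_{00}\,\cI_t\bigl[Q_\fm^\circ[0,0]\bigr](f')=-\int_0^tU^{N,\alpha}_r(\Sigma_\alpha f)\,\dd r+\cM^{N,\alpha}_t(f)+o(1),
\]
where the $\cM^{N,\alpha}(f)$ are continuous martingales and $\langle\cM^{N,\alpha}(f),\cM^{N,\beta}(g)\rangle_t\to2t\,\delta_{\alpha\beta}\,\cE_\alpha(f,g)$ in $L^2$.
\end{prop}

\begin{proof}
Let
\[
\theta(q)=\frac{\fm(q)}{D\omega(q)+D\omega(k-q)-iv_\alpha k},\qquad\chi=Q_\theta[w,w](k).
\]
We have $|\theta(q)|\lesssim(q^2+N^{-1})^{-1}$, so $\|\chi\|^2\lesssim N^{3/2}$ and $\chi$ is a corrector. Substituting $q=pN^{-1/2}$ in a Riemann sum gives, uniformly in $\ell=Nk$,
\[
N^{-1/2}\Av\theta-\vartheta(\ell)\to0,\qquad\vartheta(\ell)=\frac1{2\pi}\int_\R\frac{\dd p}{2Dp^2-iv_\alpha\ell}=\frac{1+i\sgn(v_\alpha\ell)}{4\sqrt{D|v_\alpha\ell|}}.
\]
Note that $\sigma_\alpha(\ell)=2(G^\alpha_{00})^2\ell^2\vartheta(\ell)$.

\emph{The drift.} Since $v_0=0$, we have $A\chi=0$. The second order term in $S\chi$ vanishes because $k\ne0$. With $\zeta=\sum_\gamma M_{0\gamma}\xi^\gamma$, \eqref{eq:gen} gives
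\[
(iv_\alpha k+L)\chi=Q_{iv_\alpha k\theta}[w,w]-Q_{\theta\omega}[\zeta,w]-Q_{\theta\omega(k-\cdot)}[w,\zeta].
\]
The three multipliers are admissible. By Lemma \ref{lem:repl}(c) and Theorem \ref{thm:cross}, the last two forms can be replaced by $DQ^\circ_{\theta\omega}[0,0]$ and $DQ^\circ_{\theta\omega(k-\cdot)}[0,0]$. The first form has the diagonal part $iv_\alpha k(\Av\theta)\widehat{w^2}(k)$. Its coefficient is $O(N^{-1/2})$, so Lemma \ref{lem:repl}(d) applies with $F=w^2-1$. By the definition of $\theta$ and by \eqref{eq:G},
\[
Q^\circ_\fm[0,0]\approx-(iv_\alpha k+L)\chi-2iG^\alpha_{00}\,k(\Av\theta)\,\hat\eta^\alpha(k).
\]
Multiply by $G^\alpha_{00}$ and apply $\cI_t[\,\cdot\,](f')$. Since $a_{f'}(k)=-iNk\,a_f(k)$, the last term gives $-\int_0^tU_r^{N,\alpha}(\Sigma_\alpha f)\dd r+o(1)$. For the other one, apply It\^o's formula to the real process
\[
\chi_s^{\alpha,f}=G^\alpha_{00}\sum_ka_{f'}(k)e^{iv_\alpha ks}\chi(k).
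\]
The boundary terms are $o(1)$ by Lemma \ref{lem:KV}. What is left is $N^{-1}$ times the martingale part of $\chi^{\alpha,f}$ at time $tN^{3/2}$, which we call $\cM_t^{N,\alpha}(f)$.

\emph{The brackets.} The bracket in the statement equals $2N^{-2}\int_0^{tN^{3/2}}\Gamma_s\,\dd s$, where
\[
\Gamma_s=D\sum_p\omega(p)\,\nabla_p\chi_s^{\alpha,f}\cdot\overline{\nabla_p\chi_s^{\beta,g}} .
\]
The only non-zero component of $\nabla_p\chi(k)$ is $\Lambda^{-1/2}(\theta(p)+\theta(k-p))\hat w(k-p)$. Therefore
\[
\Gamma_s=G^\alpha_{00}G^\beta_{00}\sum_{k,k'}a_{f'}(k)\overline{a_{g'}(k')}\,e^{i(v_\alpha k-v_\beta k')s}\,\Lambda^{-1/2}Q_{m_{kk'}}[w,w](k-k'),
\]
with $|m_{kk'}(q)|\lesssim(q^2+N^{-1})^{-1}$, so that $\Av|m_{kk'}|^2\lesssim N^{3/2}$. Terms with different values of $k-k'$ are uncorrelated. There are $O(\Lambda/N)$ such values. By \eqref{eq:poly} and Cauchy--Schwarz in $k$, each of them contributes $O(\Lambda^{-1}N^{3/2})$ to the variance. Hence $\Var(N^{-1/2}\Gamma_s)\lesssim N^{-1/2}$, and $\Gamma_s$ can be replaced by its mean.

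Only $k=k'$ contributes to the mean, and $\Av|m_{kk}|\lesssim N^{1/2}$. If $\alpha\ne\beta$, the time average of $e^{i(v_\alpha-v_\beta)ks}$ is $O(N^{-1/2})$, so the limit is zero. If $\alpha=\beta$, then
\[
N^{-1/2}\Av m_{kk}=\frac1{2\pi}\int\frac{4Dp^2\,\dd p}{4D^2p^4+v_\alpha^2\ell^2}+o(1)=2\re\vartheta(\ell)+o(1).
\]
So $N^{-1/2}\E\Gamma_s\to\cE_\alpha(f,g)$, uniformly in $s$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By \eqref{eq:gen},
\[
(iv_\alpha k+L)\hat\eta^\alpha(k)=-iv_\alpha k(\hat\xi^\alpha-\hat\eta^\alpha)(k)+O(N^{-2})\quad\text{in }L^2(\nu).
\]
The martingale part of $U^{N,\alpha}(f)$ has variance $O(N^{-1/2})$. Hence
\[
U^{N,\alpha}_t(f)-U^{N,\alpha}_0(f)=\cI_t\bigl[v_\alpha(\hat\xi^\alpha-\hat\eta^\alpha)\bigr](f')+o(1).
\]
Expand the current by Lemma \ref{lem:repl}(e). The terms with $\beta\ne\gamma$ are negligible by Theorem \ref{thm:cross}. For $\beta=\gamma\notin\{0,\alpha\}$, write $\fm=m_K+(\fm-m_K)$ with $m_K(q)=\tilde\iota(Nq/K)$. Apply Theorem \ref{thm:cross} to the first part and Theorem \ref{thm:BG} to the second, and let $K\to\infty$. These terms are thus negligible too. With Proposition \ref{prop:static} we obtain
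\begin{equation}\label{eq:dec}
U^{N,\alpha}_t(f)-U^{N,\alpha}_0(f)=-\int_0^tU_r^{N,\alpha}(\Sigma_\alpha f)\,\dd r+\lambda_\alpha\cB_t^{N,\alpha}(f')+\cM_t^{N,\alpha}(f)+o(1),
\end{equation}
where $\cB^{N,\alpha}=\cI[Q^\circ_\fm[\alpha,\alpha]]$.

Let $\cB^{N,\alpha,K}=\cI[Q_{m_K}[\eta^\alpha,\eta^\alpha]]$. Since $\Av m_K=O(K/N)$, the diagonal part of this form is negligible. By Theorem \ref{thm:BG}, for $K\ge K_0$,
\begin{equation}\label{eq:tail}
\limsup_N\E\sup_{t\le T}\bigl|\cB_t^{N,\alpha}(f)-\cB_t^{N,\alpha,K}(f)\bigr|^2\lesssim TK^{-1/2}.
\end{equation}
None of our estimates depends on the phases of the $a_f(k)$. So, by stationarity, \eqref{eq:tail} also holds for increments over any time interval, with $T$ replaced by its length.

\subsection{Tightness}

The initial values are bounded in $L^2$. The integral in \eqref{eq:dec} and, for fixed $K$, the process $\cB^{N,\alpha,K}(f)$ have time derivatives that are bounded in $L^2$, so they are tight. Then $\cB^{N,\alpha}(f)$ is tight by \eqref{eq:tail}. The martingales converge to Brownian motions by Proposition \ref{prop:static}. Hence $U^{N,\alpha}(f)$ is tight.

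\subsection{Characterisation of the limit points}

Pass to a subnet along which the joint law of any finite collection of the above processes converges. Denote the limits by $U^\alpha$, $\cB^\alpha$, $\cM^\alpha$. We check Definition \ref{def:energy}.

Item (i) is the central limit theorem under $\nu$. For (ii), the time derivative of $\cB^{N,\alpha,K}(f)$ is the centred quadratic form of the field $U^{N,\alpha}_t$ with kernel $f(y)K\iota(K(y-y'))$. The Fourier transform of this kernel is smooth and compactly supported. Approximate it in $L^2$ by finite sums of products of Fourier transforms of functions in $\cS_0$. By \eqref{eq:poly}, the error is small in $L^2(\nu)$, uniformly in $t$ and in large $N$. Therefore $\cB^{N,\alpha,K}(f)$ converges, jointly with the fields, to $\int_0^\cdot\mathcal Q^K(U_r^\alpha;f)\dd r$. Now (ii) follows from \eqref{eq:tail}.

The $\cM^{N,\alpha}(f)$ are martingales bounded in $L^2$ and the fields are adapted to their filtration. So \eqref{eq:dec} and Proposition \ref{prop:static} give (iii).

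For (iv), the reversed process is the model with $-B$. This changes the signs of $v_\alpha$ and $G^\alpha$, hence those of $\epsilon_\alpha$ and $\lambda_\alpha$, and leaves $\fd_\alpha$ unchanged. The field $U_{T-t}^{N,\alpha}$ is the field of the reversed process with $a_f(k)$ multiplied by a phase, so the same argument applies.

Theorem \ref{thm:uniq} now shows that the whole sequence converges and that the components of the limit are independent.

\subsection{The static mode}

We have $L\hat w(k)=-\omega(k)\hat\zeta(k)$, with
\[
\zeta=Dw+D(\xi^0-w)+\sum_{\gamma\ge1}M_{0\gamma}\xi^\gamma .
\]
The second term is fast, so its Fourier coefficient has squared $H_{-1}$ norm $O(N)$. For $\gamma\ge1$, $\hat\xi^\gamma(k)=A\chi$ with $\chi=i\hat\eta^\gamma(k)/(v_\gamma\sin k)$, and $\|\chi\|\lesssim N$, $\|\chi\|_1\lesssim1$. Run the proof of Lemma \ref{lem:KV} on $[0,TN^2]$, without phases and with prefactor $\omega(k)=O(N^{-2})$. It shows that these terms contribute $o(1)$. Thus
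\[
U^{N,0}_t(f)=U^{N,0}_0(f)+D\int_0^tU^{N,0}_r(f'')\,\dd r+\cM^{N,0}_t(f)+o(1),
\]
where $\cM^{N,0}(f)$ is a Brownian motion whose variance tends to $2Dt\|f'\|_{L^2}^2$. This gives tightness, and every limit point solves the Ornstein--Uhlenbeck martingale problem, whose solution is unique. \qed

\section{Replacement lemmas and crossed fields}\label{sec:cross}

\subsection{Multilinear forms}

For $d\in\{2,3\}$, a multiplier $c$ on $\{p_1+\dots+p_d=k\}$ defines the form
\[
\Lambda^{(1-d)/2}\sum_pc(p)\prod_i\hat F_i(p_i)=\sum_{x_1,\dots,x_d}b(x)\prod_iF_i(\eta_{x_i}).
\]
Let $Y^\circ$ be the part of the last sum in which the sites are distinct. Let $c^\circ$ be the multiplier of the kernel $b$ set to zero on the diagonals. For $d=2$, $c^\circ=c-\Av c$. For $d=3$, $c^\circ$ is $c$ minus its three averages at fixed $p_i$, plus twice its total average.

\begin{lem}\label{lem:free}
For centred square integrable $F_i$, we have $\|Y^\circ\|_{-1}^2\lesssim\Av\bigl(|c^\circ(p)|^2/|p|^2\bigr)$, where the average is over the $d-1$ free wave numbers.
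\end{lem}

\begin{proof}
Let $g$ be a test function and let $g^z$ be $g$ with the sites $z,z+1$ exchanged. Given $\eta_z+\eta_{z+1}$, the law of $\eta_{z+1}-\eta_z$ is symmetric and uniformly log-concave. Its Poincar\'e inequality gives $\|g^z-g\|\lesssim\|D_zg\|$.

For distinct sites put $\varphi(x)=\E[g\prod_iF_i(\eta_{x_i})]$. Products over different sets of sites are orthogonal. So, if $x^z$ is the image of $x$ under the transposition of $z$ and $z+1$, Bessel's inequality gives
\[
\sum_z\sum_x|\varphi(x^z)-\varphi(x)|^2\lesssim\sum_z\|g^z-g\|^2\lesssim\|g\|_1^2 .
\]
Extend $\varphi$ to $\T_\Lambda^d$ by giving to each remaining tuple the value at a tuple of distinct sites at bounded distance. Two tuples of distinct sites at bounded distance are joined by a bounded number of adjacent transpositions. Hence the nearest-neighbour Dirichlet energy of the extension is also $O(\|g\|_1^2)$. In terms of the unitary Fourier transform, $\sum_p|p|^2|\hat\varphi(p)|^2\lesssim\|g\|_1^2$. Since $\E[gY^\circ]$ is the pairing of $\varphi$ with the kernel of $Y^\circ$, Parseval's identity and Cauchy--Schwarz conclude the proof.
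\end{proof}

Because $|p|\gtrsim|k|\gtrsim N^{-1}$, we have $\Av|p|^{-2}\lesssim N$ for $d=2$ and $\Av|p|^{-2}\lesssim\log N$ for $d=3$. We shall use the case $d=2$ in the form
\begin{equation}\label{eq:H2}
\|Q^\circ_m[F,G]\|_{-1}^2\lesssim\Av_q\frac{|m(q)|^2}{q^2+k^2}+N|\Av m|^2 .
\end{equation}

\subsection{Proof of Lemma \ref{lem:repl}}

Let $F$ be centred. By the Poincar\'e inequality and the Riesz theorem, there is a square integrable $\R^n$-valued function $\tau$ of one site such that $\E[F\varphi]=\E[\tau\cdot\nabla\varphi]$ for all $\varphi$ in the single-site Sobolev space. If $F$ is fast, taking $\varphi=\eta^\gamma$ shows that $\tau$ is centred. Let $\Pi$ depend on neither $\eta_x$ nor $\eta_{x+1}$. Writing $\partial_x=\partial_{x+1}-D_x$ and integrating by parts at $x+1$, we get
\begin{equation}\label{eq:stein}
\E[gF(\eta_x)\Pi]=\E[g\,\tau(\eta_x)\cdot\xi_{x+1}\,\Pi]-\E[\tau(\eta_x)\cdot D_xg\;\Pi].
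\end{equation}
There is a similar formula with $x-1$ in place of $x+1$.

(a) By \eqref{eq:stein} with $\Pi=1$,
\begin{equation}\label{eq:onestep}
\hat F(k)=\sum_\gamma Q^\circ_e[\tau^\gamma,\xi^\gamma]+Y_1,\qquad e(q)=e^{i(k-q)},\qquad\|Y_1\|_{-1}\lesssim1 .
\end{equation}
Now use \eqref{eq:H2}.

(b) By bilinearity and symmetry, it is enough to show that $Q_m^\circ[F,G]\approx0$ when $F$ is fast. Apply \eqref{eq:stein} with $\Pi=G(\eta_y)$ to the terms with $y\ne x+1$, and its mirror image to the terms with $y=x+1$. The gradient terms have squared $H_{-1}$ norm $O(\sum_r|\check m(r)|^2)=O(1)$. The other terms are trilinear forms in centred functions at distinct sites. Their multipliers are bounded, because $m$, $\check m(0)$ and $\check m(1)$ are. By Lemma \ref{lem:free}, $\|Q^\circ_m[F,G]\|_{-1}^2\lesssim\log N$.

(c) By \eqref{eq:diag}, \eqref{eq:fast} and (a), the diagonal part has squared $H_{-1}$ norm $O(q_0^2N)=O(N^{1/3})$. For the rest use (b).

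(d) The fast part of $F$ is negligible by (a). For $\beta\ne\alpha$ let $\Omega=v_\alpha k-v_\beta\sin k$, so that $|\Omega|\gtrsim N^{-1}$, and let $\chi=b\,\hat\eta^\beta(k)/(i\Omega)$. Then $\|\chi\|^2\lesssim N$, $\|\chi\|_1\lesssim1$, and
\[
(iv_\alpha k+A)\chi=b\,\hat\eta^\beta(k)+O(N^{-1/2})\,(\hat\xi^\beta-\hat\eta^\beta)(k).
\]
By (a) and Lemma \ref{lem:KV}, $b\,\hat\eta^\beta(k)\approx0$.

(e) Take $F=\xi^\alpha-\eta^\alpha$. By \eqref{eq:onestep} and (b),
\[
\hat F(k)\approx\sum_{\beta,\gamma}t_{\beta\gamma}Q^\circ_e[\beta,\gamma],\qquad t_{\beta\gamma}=\E[\tau^\gamma\eta^\beta].
\]
By \eqref{eq:H2}, replacing $e$ by $\fm$ or by $\fm(k-\cdot)$ costs $O(q_0^{-1}+Nq_0^2)=O(N^{1/3})$ in squared $H_{-1}$ norm. Since $Q^\circ_{\fm(k-\cdot)}[\beta,\gamma]=Q^\circ_\fm[\gamma,\beta]$, we may symmetrise $t$. Finally,
\[
t_{\beta\gamma}+t_{\gamma\beta}=\E[F\eta^\beta\eta^\gamma]=-\kappa_{\alpha\beta\gamma},
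\]
because $\E[\xi^\alpha\eta^\beta\eta^\gamma]=0$. \qed

\subsection{Proof of Theorem \ref{thm:cross}}

Let $\Omega(q)=v_\alpha k-v_\beta\sin q-v_\gamma\sin(k-q)$. Suppose first that
\begin{equation}\label{eq:nonres}
|\Omega(q)|\gtrsim|q|+|k|\quad\text{on the support of }m .
\end{equation}
Put $\chi=Q_{m/(i\Omega)}[\eta^\beta,\eta^\gamma]$. By \eqref{eq:poly}, $\|\chi\|^2\lesssim N$ and $\|\chi\|_1\lesssim1$. By \eqref{eq:gen},
\[
(iv_\alpha k+A)\chi=Q_{m_1}[\eta^\beta,\eta^\gamma]+Q_{m_2}[\xi^\beta,\eta^\gamma]+Q_{m_3}[\eta^\beta,\xi^\gamma],
\]
where the $m_i$ are admissible, their sum is $m$, and $m_1=mv_\alpha k/\Omega$. As $\Av|m_1|\lesssim N^{-1}\log N$, the diagonal part of the first form is negligible. By Lemma \ref{lem:repl}(c), the right-hand side is therefore $\approx Q^\circ_m[\beta,\gamma]$. The left-hand side is negligible by Lemma \ref{lem:KV}.

If $\beta=\gamma\ne\alpha$ and $|q|\le C/N$, then $\Omega=(v_\alpha-v_\beta)k+O(N^{-3})$ and \eqref{eq:nonres} holds.

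If $\beta\ne\gamma$, then $\Omega(0)=O(N^{-1})$ and $|\Omega'|$ is bounded below on $|q|\le q_0$. Fix $\delta>0$. Condition \eqref{eq:nonres} holds on the set where $|\Omega|>\delta/N$, with a constant that depends on $\delta$. The restriction $m'$ of $m$ to the complement satisfies $\Av|m'|^2\lesssim\delta/N+1/\Lambda$. By \eqref{eq:diag} and Lemma \ref{lem:KV}, $\sn{Q^\circ_{m'}[\beta,\gamma]}^2\lesssim T^2\delta$. Let $\delta\to0$. \qed

\section{Second order Boltzmann--Gibbs principle}\label{sec:BG}

We prove Theorem \ref{thm:BG}. Throughout this section $q$ is restricted to $K/N\le|q|\le q_0$, so that
\begin{equation}\label{eq:sum}
\Av_q|q|^{-3/2}\lesssim(N/K)^{1/2},\qquad\Av_q|q|^{-5/2}\lesssim N^{3/2}.
\end{equation}

\subsection{The corrector}

Let $P_q=\{p:\sqrt{|q|}\le|p|\le2\sqrt{|q|}\}$, so that $\Av\mathbf 1_{P_q}\asymp|q|^{1/2}$, and set
\[
c(q,p)=\frac{m(q)\mathbf 1_{P_q}(p)}{\Av\mathbf 1_{P_q}},\qquad
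\mathsf T_c[H]=\Lambda^{-1}\sum_{q,p}c(q,p)\,\hat w(p)\,\hat w(q-p)\,\hat H(k-q).
\]
Then $\Av_pc=m$ and $\Av_p|c|^2\lesssim|q|^{-1/2}$. On the support of $c$, both $|p|$ and $|q-p|$ are of order $\sqrt{|q|}$.

Let $\Omega(q)=v_\alpha k-v_\beta\sin(k-q)$. Since $v_\beta\ne0$, we have $|\Omega(q)|\asymp|q|$ if $K_0$ is large enough. Define
\[
\chi=\mathsf T_{c/(i\Omega)}[\eta^\beta].
\]
Each derivative of $\chi$ in a Fourier variable is a bilinear form. It is either a form in $(w,w)$ with total wave number $q\ne0$, or a form in $(w,\eta^\beta)$. In both cases it is centred, and so is $\chi$ because $k\neq0$. Using \eqref{eq:poly} for these bilinear forms and then for $\chi$, we find
\begin{equation}\label{eq:chi}
\|\chi\|^2\lesssim\Av_q\Av_p\frac{|c|^2}{q^2}\lesssim N^{3/2},\qquad
\|\chi\|_1^2\lesssim\Av_q\Av_p\frac{|c|^2\,|q|}{q^2}\lesssim(N/K)^{1/2}.
\end{equation}
The operator $A$ does not act on $w$. Hence
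\begin{equation}\label{eq:Achi}
(iv_\alpha k+A)\chi=\mathsf T_{r_1c}[\eta^\beta]+\mathsf T_{r_2c}[\xi^\beta],\qquad r_1=\frac{v_\alpha k}{\Omega},\quad r_2=1-r_1 .
\end{equation}
Both $r_1$ and $r_2$ are bounded, and $|r_1|\lesssim|k/q|$.

\subsection{Decomposition along the diagonals}

Let $(r,H)$ be $(r_1,\eta^\beta)$ or $(r_2,\xi^\beta)$. Write $\mathsf T_{rc}[H]$ as a sum of terms $w_xw_yH(\eta_z)$. Split this sum according to whether the three sites are distinct, or $x=y$, or $y=z\ne x$, or $x=z\ne y$:
\begin{equation}\label{eq:split}
\mathsf T_{rc}[H]=\mathsf T^\circ_{rc}[H]+Q_{rm}[w^2-1,H]+Q^\circ_{m'}[w,wH]+Q^\circ_{m''}[w,wH].
\end{equation}
Here $m'(p)=\Av_qr(q)c(q,p)$ and $m''(p)=\Av_qr(q)c(q,q-p)$. We could replace $w^2$ by $w^2-1$ because $m(0)=0$.

\emph{The last two terms.} Only $|q|\asymp p^2$ contributes to $m'(p)$ and $m''(p)$, so both are $O(|p|)$. Their averages equal $\Av(rm)=O(q_0)$. The function $wH$ is centred because $\beta\ne0$. By \eqref{eq:H2}, these terms have squared $H_{-1}$ norm $O(1+Nq_0^2)$, and they are negligible.

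\emph{The first term.} The averages of $rc$ at a fixed wave number are $rm$, $m'$ and $m''$. They are bounded, so $(rc)^\circ=rc+O(1)$. By Lemma \ref{lem:free} and \eqref{eq:sum},
\begin{equation}\label{eq:cubic}
\|\mathsf T^\circ_{rc}[H]\|_{-1}^2\lesssim\Av_q\Av_p\frac{|c|^2}{|q|}+\log N\lesssim(N/K)^{1/2}+\log N .
\end{equation}

\emph{The second term.} Its diagonal part is $\Av(rm)$ times the Fourier coefficient of $(w^2-1)H$. If $H=\eta^\beta$, then $\Av|r_1m|\lesssim N^{-1}\log N$, and this part is negligible in $L^2$. If $H=\xi^\beta$, the function $(w^2-1)H$ is fast by \eqref{eq:fast}, and this part has squared $H_{-1}$ norm $O(Nq_0^2)$. For the off-diagonal part, Lemma \ref{lem:repl}(b) and Theorem \ref{thm:cross} give
\[
Q^\circ_{rm}[w^2-1,H]\approx\sum_\gamma\kappa_{\gamma00}\,Q^\circ_{rm}[\gamma,\beta]\approx\kappa_{\beta00}\,Q^\circ_{rm}[\beta,\beta].
\]

Insert these estimates in \eqref{eq:split} and \eqref{eq:Achi}. As $r_1+r_2=1$,
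\[
\kappa_{\beta00}\,Q^\circ_m[\beta,\beta]\approx(iv_\alpha k+A)\chi-\mathsf T^\circ_{r_1c}[\eta^\beta]-\mathsf T^\circ_{r_2c}[\xi^\beta].
\]
By (H2), $\kappa_{\beta00}\ne0$. Lemma \ref{lem:KV}, together with \eqref{eq:chi} and \eqref{eq:cubic}, yields $\sn{Q^\circ_m[\beta,\beta]}^2\lesssim TK^{-1/2}$. \qed

\appendix

\section{Mode coupling theory}\label{app:mct}

Let $\mathsf s$ be the Legendre transform of the logarithmic moment generating function of the marginal of $\nu$. In the equilibrium with mean $\rho$, the expectation of $\xi$ is $\nabla\mathsf s(\rho)$. The Euler equations of \eqref{eq:sde} are therefore $\partial_t\rho+\partial_y(B\nabla\mathsf s(\rho))=0$. In our coordinates $\nabla^2\mathsf s(0)=I$ and $\partial_\alpha\partial_\beta\partial_\gamma\mathsf s(0)=-\kappa_{\alpha\beta\gamma}$. So the current of mode $\alpha$ is
\[
v_\alpha\rho^\alpha+\sum_{\beta,\gamma}G^\alpha_{\beta\gamma}\rho^\beta\rho^\gamma+O(|\rho|^3),
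\]
with $G^\alpha$ as in \eqref{eq:G}. Under (H1), $G^0=0$. For $n=2$ and $G^1_{11}\ne0$ this is the pair (modified KPZ, diffusive) of \cite{SS}.

The two-point function of mode $0$ is a heat kernel, whose squared $L^2$ norm at time $\tau$ is $(8\pi D\tau)^{-1/2}$. Its contribution to the memory kernel of mode $\alpha$ is
\[
2(G^\alpha_{00})^2\ell^2\int_0^\infty\frac{e^{iv_\alpha\ell\tau}}{\sqrt{8\pi D\tau}}\,\dd\tau=\sigma_\alpha(\ell).
\]
Thus mode coupling theory gives the linear part of the limit exactly.

\section{The critical Burgers equation}\label{app:uniq}

\subsection{The generator}

Let $\mu$ be the law of the white noises in Definition \ref{def:energy}(i). We identify the $j$-th chaos of $L^2(\mu)$ with symmetric kernels $\psi(\ell_1,\dots,\ell_j)$ in Fourier variables, each $\ell_i$ carrying a component index. Up to factors of $2\pi$, the squared norm is $j!\int|\psi|^2$. A \emph{polynomial} is a polynomial in finitely many variables $U^\alpha(f)$ with $f\in\cS_0$.

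The generator of the linear part of \eqref{eq:cbe} is $\cL_0+\cL_1$. Here $-\cL_0$ is multiplication by $\mathsf E=\sum_i\fd_{\alpha_i}|\ell_i|^{3/2}$, and $\cL_1$ is multiplication by an imaginary function of modulus at most $\mathsf E$. In this appendix $\|\psi\|_{\pm1}=\|\mathsf E^{\pm1/2}\psi\|$.

Let $\cG^K$ be the derivation on polynomials defined by $\cG^KU^\alpha(f)=\lambda_\alpha\mathcal Q^K(U^\alpha;f')$. For a polynomial $\psi$ and large $K$, the product formula for Wiener integrals gives
\[
\cG^K\psi=\cG_+^K\psi-\cG_+^*\psi ;
\]
see \cite[Section 2]{GP}. The double contraction vanishes because $\int(f_1f_2f_3)'=0$. Up to a constant of fixed modulus, $\cG_+\psi$ is the symmetrisation of
\[
j\,\lambda_{\alpha_1}\delta_{\alpha_1\alpha_2}\,(\ell_1+\ell_2)\,\psi(\ell_1+\ell_2,\ell_3,\dots,\ell_{j+1}),
\]
and $\cG_+^K$ has the additional factor $\tilde\iota(\ell_1/K)$.

Splitting $\ell$ into $\ell_1$ and $\ell-\ell_1$ turns $\mathsf E$ into a quantity which is at least a constant times $\mathsf E+|\ell_1|^{3/2}$. Also $\int(\mathsf E+|\ell_1|^{3/2})^{-1}\dd\ell_1\lesssim\mathsf E^{-1/3}$ and $\sum_i\ell_i^2\lesssim\mathsf E^{4/3}$. By the symmetry of $\psi$,
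\begin{equation}\label{eq:sector}
\|\cG_+\psi\|_{-1}^2\lesssim(j+1)!\,j\int\Bigl(\sum_i\ell_i^2\Bigr)\mathsf E^{-1/3}|\psi|^2\lesssim(j+1)^2\|\psi\|_1^2 .
\end{equation}
By dominated convergence, $\cG^K_+\psi\to\cG_+\psi$ in $\|\cdot\|_{-1}$. We put $\cL=\cL_0+\cL_1+\cG_+-\cG_+^*$.

\subsection{Proof of Theorem \ref{thm:uniq}}

\emph{Step 1: It\^o's formula.} Let $U$ be a stationary energy solution. Let $Z^K_{s,t}$ be the difference which appears in Definition \ref{def:energy}(ii). We have $\E|Z^K_{s,t}|^2\lesssim|t-s|K^{-1/2}$. Comparing with the cutoff $K'=K\vee|t-s|^{-2/3}$, and using that $\mathcal Q^{K'}$ has variance $O(K')$, we also get $\E|Z^K_{s,t}|^2\lesssim|t-s|^{4/3}$. Hence
\[
\|Z^K_{s,t}\|_{L^2}\lesssim|t-s|^{7/12}K^{-1/8}.
\]
In particular, $\cB$ has zero quadratic variation along dyadic partitions, and the increments of $U(f)$ are $O(|t-s|^{1/2})$ in $L^2$. Since $U$ has Gaussian marginals, the increments of any polynomial of $U$ are $O(|t-s|^a)$ in $L^2$ for every $a<1/2$.

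Choose $a>5/12$ and compare successive dyadic partitions. This shows that the Riemann sums of a polynomial of $U$ against $Z^K$ converge in $L^1$ to a limit of size $O(K^{-1/8})$. F\"ollmer's It\^o formula \cite{Fo} then gives, for every polynomial $\psi$,
\begin{equation}\label{eq:ito}
\psi(U_t)-\psi(U_s)=\lim_{K\to\infty}\int_s^t(\cL_0+\cL_1+\cG^K)\psi(U_r)\,\dd r+\cM^\psi_t-\cM^\psi_s .
\end{equation}
The limit is in $L^1$, and $\cM^\psi$ is a martingale whose variance grows at rate $2\|\psi\|_1^2$.

\emph{Step 2: the energy estimate.} By (iv), formula \eqref{eq:ito} holds for the reversed process, with the signs of $\cL_1$ and $\cG^K$ changed. Adding the two formulas expresses $\int\cL_0\psi(U_r)\dd r$ through a forward and a backward martingale. For step functions $r\mapsto\psi_r$ with polynomial values, this gives
\begin{equation}\label{eq:trick}
\E\Bigl|\int\cL_0\psi_r(U_r)\,\dd r\Bigr|^2\lesssim\int\|\psi_r\|_1^2\,\dd r .
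\end{equation}
Let $\Phi$ be a bounded function of $(U_r)_{r\le s}$. For $t\ge s$ define $\varrho_t\in L^2(\mu)$ by $\varrho_t(U_t)=\E[\Phi\mid U_t]$. By \eqref{eq:trick} and duality, $\int_s^T\|\varrho_t\|_1^2\,\dd t\lesssim\E\Phi^2$. We can therefore multiply \eqref{eq:ito} by $\Phi$, take expectations and let $K\to\infty$:
\begin{equation}\label{eq:kolm}
\langle\varrho_t,\psi\rangle-\langle\varrho_s,\psi\rangle=\int_s^t\langle\varrho_r,\cL\psi\rangle\,\dd r .
\end{equation}
By continuity, this extends to square integrable $\Phi$.

\emph{Step 3: uniqueness for \eqref{eq:kolm}.} Let $\varrho$ be any weakly continuous solution, bounded in $L^2(\mu)$, with $\int\|\varrho_t\|_1^2\dd t<\infty$. Write $\varrho^j$ for its chaos components. Polynomials are dense in each chaos for the norm $\|\cdot\|+\|\cdot\|_1$. By \eqref{eq:sector}, $\partial_t\varrho^j$ is square integrable in time for the norm $\|\cdot\|_{-1}$. So $\|\varrho^j_t\|^2$ is absolutely continuous, and summing its derivative over $j\le J$ gives
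\[
\sum_{j\le J}\Bigl(\|\varrho_t^j\|^2-\|\varrho_s^j\|^2+2\int_s^t\|\varrho_r^j\|_1^2\,\dd r\Bigr)=2\int_s^t\langle\cG_+\varrho_r^J,\varrho_r^{J+1}\rangle\,\dd r .
\]
By \eqref{eq:sector}, the right-hand side is $O((J+1)b_Jb_{J+1})$, where $b_j^2=\int_s^T\|\varrho_r^j\|_1^2\dd r$. Since $\sum_jb_j^2<\infty$, it tends to zero along a subsequence. Thus
\begin{equation}\label{eq:energy}
\|\varrho_t\|^2+2\int_s^t\|\varrho_r\|_1^2\,\dd r=\|\varrho_s\|^2 .
\end{equation}
The equation is linear, so $\varrho_s$ determines $\varrho_t$.

By induction on the number of times, the finite-dimensional distributions of $U$ are now determined. Finally, each component of a solution solves its own equation, and independent copies of the components form a solution of the system. By uniqueness, the components are independent. \qed

\subsection{Proof of Proposition \ref{prop:new}}

The rescaled process satisfies Definition \ref{def:energy} with the same parameters. The first claim thus follows from Theorem \ref{thm:uniq}.

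Next let $\Phi=\varrho_0(U_0)$ with $\varrho_0$ a polynomial, and let $b(t)^2=\int_0^t\|\varrho_r\|_1^2\dd r$. By \eqref{eq:energy} and \eqref{eq:kolm},
\[
2b(t)^2=\|\varrho_0\|^2-\|\varrho_t\|^2\le2\langle\varrho_0-\varrho_t,\varrho_0\rangle\le2\sqrt t\,b(t)\,\|\cL\varrho_0\|_{-1}.
\]
So $b(t)^2=O(t)$. The averages $t^{-1}\int_0^t\varrho_r\dd r$ are then bounded in $\|\cdot\|_1$, and they converge to $\varrho_0$ weakly for this norm. By \eqref{eq:kolm},
\[
\langle\varrho_t,\psi\rangle=\langle\varrho_0,\psi\rangle+t\langle\varrho_0,\cL\psi\rangle+o(t).
\]
Take $\psi=U(f)$. The choice $\varrho_0=U(g)$ gives \eqref{eq:two}, and $\varrho_0=U(g)^2$ gives \eqref{eq:three}. \qed

\begin{thebibliography}{99}\small
\bibitem{BGJ} C. Bernardin, P. Gon\c calves, M. Jara. $3/4$-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise. \emph{Arch. Ration. Mech. Anal.} 220 (2016).
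\bibitem{CCGO} G. Cannizzaro, P. Cardoso, L. Gr\"afner, A. Occelli. Equilibrium fluctuations for a multi-species particle system with long jumps. arXiv:2604.03777.
\bibitem{CGMO} G. Cannizzaro, P. Gon\c calves, R. Misturini, A. Occelli. From ABC to KPZ. arXiv preprint (2023).
\bibitem{CKM} G. Cannizzaro, T. Klose, Q. Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945.
\bibitem{CW} A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.} 8 (2001).
\bibitem{DS} H. Da Cunha, M. Sasada. Stationary fluctuations for an exclusion process with mass and energy conservation. arXiv:2606.01937.
\bibitem{Fo} H. F\"ollmer. Calcul d'It\^o sans probabilit\'es. \emph{S\'eminaire de Probabilit\'es} XV (1981).
\bibitem{GJ14} P. Gon\c calves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
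\bibitem{GJ18} P. Gon\c calves, M. Jara. Density fluctuations for exclusion processes with long jumps. \emph{Probab. Theory Related Fields} 170 (2018).
\bibitem{GPP} L. Gr\"afner, N. Perkowski, S. Popat. Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions. arXiv preprint (2024).
\bibitem{GuJ} M. Gubinelli, M. Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).
\bibitem{GP} M. Gubinelli, N. Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{HO} K. Hayashi, S. Olla. Nonlinear fluctuations for a chain of weakly anharmonic oscillators with stochastic perturbation. arXiv:2510.12922.
\bibitem{HTV} I. Horv\'ath, B. T\'oth, B. Vet\H o. Relaxed sector condition. \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 7 (2012).
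\bibitem{JKO} M. Jara, T. Komorowski, S. Olla. Superdiffusion of energy in a chain of harmonic oscillators with noise. \emph{Comm. Math. Phys.} 339 (2015).
\bibitem{JM} M. Jara, G. Moreno Flores. Stationary directed polymers and energy solutions of the Burgers equation. \emph{Stochastic Process. Appl.} 130 (2020).
\bibitem{KLO} T. Komorowski, C. Landim, S. Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244 (2004).
\bibitem{LY} C. Landim, H.-T. Yau. Fluctuation-dissipation equation of asymmetric simple exclusion processes. \emph{Probab. Theory Related Fields} 108 (1997).
\bibitem{MQR} K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{Mo} Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
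\bibitem{PSSS} V. Popkov, A. Schadschneider, J. Schmidt, G. M. Sch\"utz. Fibonacci family of dynamical universality classes. \emph{Proc. Natl. Acad. Sci. USA} 112 (2015).
\bibitem{PSSS2} V. Popkov, A. Schadschneider, J. Schmidt, G. M. Sch\"utz. Exact scaling solution of the mode coupling equations for non-linear fluctuating hydrodynamics in one dimension. \emph{J. Stat. Mech.} (2016), 093211.
\bibitem{PS} M. Pr\"ahofer, H. Spohn. Exact scaling functions for one-dimensional stationary KPZ growth. \emph{J. Stat. Phys.} 115 (2004).
\bibitem{Sch} G. M. Sch\"utz. On the Fibonacci universality classes in nonlinear fluctuating hydrodynamics. arXiv:1710.09121.
\bibitem{Se} S. Sethuraman. On microscopic derivation of a fractional stochastic Burgers equation. \emph{Comm. Math. Phys.} 341 (2016).
\bibitem{Sp} H. Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. \emph{J. Stat. Phys.} 154 (2014).
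\bibitem{SS} H. Spohn, G. Stoltz. Nonlinear fluctuating hydrodynamics in one dimension: the case of two conserved fields. \emph{J. Stat. Phys.} 160 (2015).
\end{thebibliography}

\end{document}
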